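# Almost every solution is turbulent: cascades through resonances at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carles and Cheverry traced turbulent effects in magnetized plasmas to a dispersion relation that stays bounded at infinite wave number. In dimension $d\ge2$ its limit depends on the direction. We show that this makes almost every solution of a fully nonlinear, unforced Hamiltonian model unbounded in $H^s(\mathbb T^d)$, for every $s>d/2$. We prove the same for the associated envelope equation, the non-elliptic nonlinear Schrödinger equation, with a polynomial rate. That result holds for every irrational indefinite form if $d\ge3$ and for almost every one if $d=2$. "Almost every solution" is meant both in the sense of prevalence and in the sense of Baire. The data need not be small.

## 1. Introduction

Carles and Cheverry [3] study the equation
$$\partial_tu-\frac i\varepsilon\,p(\varepsilon D_x)u=F,\qquad x\in\mathbb R,$$
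where $p(\xi)\to1$ as $|\xi|\to\infty$. Short waves then share almost the same frequency and hardly move, so an oscillating source piles them up. They call this *quasi-rectification* and propose it as an origin of turbulence. Their nonlinear results concern two Picard iterates, on a bounded interval of slow time, in one dimension.

This leaves open whether such a dispersion relation really sends energy to arbitrarily small scales, and whether it does so for typical solutions. We answer both questions for two models in dimension $d\ge2$. Subsection 1.1 isolates the mechanism, Subsection 1.2 presents the equations, and Subsection 1.3 contains the theorems.

### 1.1. A toy model

Two short waves coupled by a long one obey the Zakharov–Shabat system
$$\dot a=iza+iq(t)b,\qquad \dot b=-izb-i\bar q(t)a,\qquad (a,b)(0)=(1,0).$$
Here $2z$ is the sum of their frequencies, and $q$ is the pump. If $q=q_0e^{2i\omega t}$, then $a$ is bounded for $|z-\omega|>|q_0|$ and grows exponentially for $|z-\omega|<|q_0|$. For an arbitrary pump, the classical trace formula (see [27]) reads
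$$\int_{\mathbb R}\log|a(T,z)|\,dz=\frac\pi2\int_0^T|q(t)|^2dt .$$

**Fact 1.** *A pump can avoid resonance with one value of $z$. However irregular it is, it cannot avoid resonance with all of them.*

In a nonlinear equation the pump is the solution itself, whose long time behavior is unknown. Fact 1 makes that knowledge unnecessary, provided arbitrarily short waves supply enough values of $z$. We call these values *resonances at infinity*.

### 1.2. Two nonlinear models

We work on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\ge2$, without source, and we scale out $\varepsilon$. The first model is
$$\partial_tu-ip(D)u=ip(D)\big(\sigma(\phi)-\phi\big),\qquad u=\phi+i\psi, \tag{1.1}$$
with $\phi,\psi$ real. Equivalently,
$$\partial_t\phi=-p(D)\psi,\qquad \partial_t\psi=p(D)\sigma(\phi). \tag{1.2}$$

**Assumption 1.1** (A band of resonances). The symbol $p:\mathbb Z^d\to[0,1]$ is even and vanishes exactly at $\xi=0$. For each $z\in[0,1]$ there is a sequence with $|\xi_n|\to\infty$ and $p(\xi_n+l)\to z$ for every $l\in\mathbb Z^d$.

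**Assumption 1.2** (Nonlinearity of exponential type). The function $\sigma$ is smooth on $\mathbb R$, and $0<\sigma'\le\sigma''\le2\sigma'$.

The basic example is the whistler dispersion relation (2.1) with $\sigma(\phi)=e^\phi$. The second model is
$$\partial_tu-iQ(D)u=if(|u|^2)u. \tag{1.3}$$

**Assumption 1.3** (Irrational indefinite form). The real quadratic form $Q$ is nondegenerate and indefinite. If $d\ge3$, it is not a multiple of an integral form. If $d=2$, then $Q(\alpha,1)=0$ for some $\alpha$ in a set $\mathcal A\subset\mathbb R$ of full measure, defined in Subsection 3.2.

**Assumption 1.4** (Genuine nonlinearity). The function $f$ is real and smooth on $[0,\infty)$, and $f'\ne0$ on $(0,\infty)$. For some $\mu\ge0$ and all $\varrho\ge1$,
$$C^{-1}\varrho^{-\mu}\le|f'(\varrho)|,\qquad |f'(\varrho)|+\varrho|f''(\varrho)|\le C\varrho^\mu .$$

### 1.3. Statement of main results

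For $s>d/2$ and $u_0\in H^s=H^s(\mathbb T^d;\mathbb C)$, set
$$\mathcal N_s(T)=\sup_{0\le t\le T}\|u(t)\|_{H^s},$$
with $\mathcal N_s(T)=\infty$ if the solution does not exist on $[0,T]$.

A Borel set $S\subset H^s$ is *shy* if some compactly supported probability measure gives measure zero to all its translates. A property holds for *almost every* $u_0$ if it fails only inside a shy set. This is the standard extension of "Lebesgue almost everywhere" to infinite dimension, and countable unions of shy sets are shy [6, 14].

**Theorem 1.5** (Bounded dispersion relations). *Let Assumptions 1.1 and 1.2 hold, and let $s>d/2$. For almost every $u_0\in H^s$, the solution of (1.1) is unbounded in $H^s$. More precisely, one of the following holds.*

1. *On its interval of existence, the solution is unbounded in $H^{s_0}$ for every $s_0\in(d/2,s]$.*
2. *The solution is global, and for some $\kappa>0$ we have $\mathcal N_s(T)\ge e^{\kappa T}$ for all large $T$.*

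When (1) fails, $\mathcal N_s$ grows at most exponentially, so the form of the rate in (2) is sharp.

**Corollary 1.6** (General quadratic nonlinearities). *Let Assumption 1.1 hold, and let $s>d/2$. Let $\sigma$ be any smooth function with $\sigma'(0)>0$ and $\sigma''(0)\neq0$. There is $\delta>0$ such that, for almost every $u_0\in H^s$, however small, the solution of (1.1) either reaches $\|\phi(t)\|_{L^\infty}>\delta$ or is unbounded in $H^s$.*

**Theorem 1.7** (Non-elliptic Schrödinger equations). *Let Assumptions 1.3 and 1.4 hold, let $s>d/2$, and put $\nu=2d\,(1+(d+3)\mu)$. For almost every $u_0\in H^s$ there is $\kappa>0$ such that the solution of (1.3) satisfies*
$$\mathcal N_s(T)\ge\kappa\Big(\frac T{\log T}\Big)^{s/\nu}\qquad\text{for all large }T.$$
*For the cubic equation, with either sign, the exponent is $s/(2d)$.*

All three statements also hold on a residual subset of $H^s$, with "for all large $T$" replaced by "along a sequence $T\to\infty$".

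The theorems allow blow-up in finite time. For saturated nonlinearities in dimension two, solutions are global and Theorem 1.7 gives growth over infinite time (Remark 5.4).

Section 2 motivates the models. Section 3 collects tools and discusses earlier work. Section 4 proves two quantitative forms of Fact 1, and Section 5 applies them to the nonlinear equations.

## 2. The origin of the models

This section is motivation only. We do not claim a derivation from the Vlasov–Maxwell system.

### 2.1. Resonance cones

In a dense cold plasma with magnetic field along a unit vector $\mathbf n$, the usual approximation of the whistler branch is [26]
$$p(\xi)=\frac{|\xi|\,|\mathbf n\cdot\xi|}{1+|\xi|^2}. \tag{2.1}$$
Along $\mathbf n$ it satisfies $p\to1$ and $|\xi|^4p''\to-6$, like the R-wave of [3]. Along a unit vector $\theta$ its limit is $|\mathbf n\cdot\theta|$. Thus the single resonance of the one-dimensional theory opens into the band $[0,1]$. Assumption 1.1 holds when the components of $\mathbf n$ are rationally independent: take for $\xi_n$ a lattice point closest to $n\theta$.

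The same is true of $p(\xi)=|\mathbf n\cdot\xi|/\langle\xi\rangle$. With this symbol and $\sigma=\exp$, system (1.2) gives
$$(1-\Delta)\,\partial_t^2\phi=(\mathbf n\cdot\nabla)^2e^\phi .$$
This is an anisotropic improved Boussinesq equation with the Toda nonlinearity (compare [25]).

### 2.2. The envelope equation

The envelope of a wave train obeys a Schrödinger equation whose symbol is half the Hessian of $p$; see for instance [18]. At large wave numbers, $p$ is close to a function $p_\infty$ homogeneous of degree zero. Euler's relations give
$$p_\infty''(\xi)\,\xi=-\nabla p_\infty(\xi),\qquad \xi\cdot\nabla p_\infty(\xi)=0 .$$
Wherever $\nabla p_\infty\ne0$, the vector $\xi$ is therefore isotropic for the Hessian without lying in its kernel. So the Hessian is indefinite, which leads to (1.3). The cubic case of (1.3) also describes wave trains on deep water.

## 3. General setting

We fix notation, identify the resonances at infinity of $Q$, prove two elementary lemmas, and then compare with earlier work.

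### 3.1. The Cauchy problem

The measure $dx$ on $\mathbb T^d$ has total mass one. Both equations are locally well posed in the algebra $H^s$, $s>d/2$. By Moser's estimates, the $H^s$ norm grows at most exponentially while $\|u\|_{L^\infty}$ stays bounded. The sets $\{u_0:\mathcal N_s(T)\le R\}$ are closed in $H^s$.

Since $p(0)=0$, we may add a constant to $\sigma$ so that $\sigma(-\infty)=0$. Integrating Assumption 1.2 then gives
$$0<\sigma\le\sigma'\le2\sigma. \tag{3.1}$$
Let $G'=\sigma$. System (1.2) conserves the means $\phi_0=\int\phi$ and $\psi_0=\int\psi$, as well as
$$\mathcal H=\int\Big(\tfrac12(\psi-\psi_0)^2+G(\phi)-G(\phi_0)\Big)dx .$$
By strict convexity, $\mathcal H>0$ unless $u$ is constant.

Equation (1.3) conserves $\|u\|_{L^2}$. After a gauge change we may assume $f(0)=0$.

### 3.2. Resonances at infinity of a quadratic form

Let $B$ be the polar form of $Q$, and let $\Gamma$ be the group of matrices in $SL_d(\mathbb Z)$ congruent to the identity modulo 2. We use the following known property:
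$$\{Q\circ\gamma:\gamma\in\Gamma\}\ \text{ is dense in }\ \{Q\circ g:g\in SL_d(\mathbb R)\}. \tag{3.2}$$

For $d\ge3$, Ratner's orbit closure theorem [24] implies that $SO(Q)\Gamma$ is dense in $SL_d(\mathbb R)$ whenever $Q$ is nondegenerate, indefinite and not a multiple of an integral form. This is the standard route to Margulis's theorem on the Oppenheim conjecture [23, §1.2], and it applies to any subgroup of finite index in $SL_d(\mathbb Z)$.

For $d=2$, the orbit of $SO(Q)$ is a geodesic whose endpoints are the two null directions of $Q$. The geodesic flow on $SL_2(\mathbb R)/\Gamma$ is ergodic, so almost every forward orbit is dense. Orbits with the same forward endpoint are asymptotic. Hence the set $\mathcal A$ of endpoints of dense forward orbits has full measure, and (3.2) holds if $Q(\alpha,1)=0$ for some $\alpha\in\mathcal A$.

**Lemma 3.1** (Every real number is a resonance). *For all $k\in\mathbb Z^d$ and $z\in\mathbb R$ there is a sequence $\xi_n\in\mathbb Z^d$ such that*
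$$Q(\xi_n)+Q(k-\xi_n)\to2z,\qquad |B(\xi_n,l)|\to\infty\quad\text{for all }l\in\mathbb Z^d\setminus\{0\}.$$

*Proof.* Write $m\equiv k$ for congruence modulo 2. If $m=2\xi-k$, then $Q(\xi)+Q(k-\xi)=\frac12(Q(m)+Q(k))$. Fix an open interval $I$ and a finite set $\mathcal L\subset\mathbb Z^d\setminus\{0\}$. By a diagonal argument, it suffices to find a sequence of vectors $m\equiv k$ with $Q(m)\in I$ along which $|B(m,l)|\to\infty$ for all $l\in\mathcal L$.

*Step 1.* Let $U_n$ be the set of $g\in SL_d(\mathbb R)$ for which there exist $m_1,\dots,m_n\equiv k$ with $Q(gm_i)\in I$, every subfamily of at most $d$ of them being linearly independent. This set is open. We show by induction that it is dense, starting from $U_0=SL_d(\mathbb R)$.

Take $g\in U_n$, and fix $\lambda\in I$ and vectors $v_0,v_1$ with $Q(v_0)=0$, $B(v_0,v_1)=1$. After a small change of $g$, the vector $v=g^{-1}v_0$ lies in no subspace spanned by fewer than $d$ of the $m_i$. For large $t$, choose $m\equiv k$ with $m=tv+O(1)$. It avoids the same subspaces.

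The real vector $m'=g^{-1}(tv_0+\frac\lambda{2t}v_1)$ satisfies $Q(gm')=\lambda+O(t^{-2})$. Both $m/t$ and $m'/t$ are within $O(1/t)$ of $v$. So $m'=g'm$ for some $g'=\mathrm{Id}+O(1/t)$ in $SL_d(\mathbb R)$. For large $t$ we get $gg'\in U_{n+1}$.

*Step 2.* Let $n=(d-1)|\mathcal L|+1$. By Baire's theorem, there is $g\in U_n$ such that $Q'=Q\circ g$ satisfies $Q'(m)\neq Q(l)$ for all $m\in\mathbb Z^d\setminus\{0\}$ and $l\in\mathcal L$. By (3.2), choose $\gamma_j\in\Gamma$ with $Q_j=Q\circ\gamma_j\to Q'$.

For $l\in\mathcal L$, the integer vectors $l_j=\gamma_j^{-1}l$ satisfy $Q_j(l_j)=Q(l)$. They have no constant subsequence, by the choice of $g$. Hence $|l_j|\to\infty$, and we may assume $l_j/|l_j|\to\theta_l$.

Let $B'$ be the polar form of $Q'$. Each hyperplane $B'(\cdot,\theta_l)=0$ contains at most $d-1$ of the $m_i$, so some $m_i$ lies in none of them. Then $\gamma_jm_i\equiv k$, we have $Q(\gamma_jm_i)\in I$ for large $j$, and
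$$B(\gamma_jm_i,l)=|l_j|\,\big(B'(m_i,\theta_l)+o(1)\big),$$
whose modulus tends to infinity. ∎

### 3.3. Two elementary lemmas

**Lemma 3.2** (Sampling). *Let $g$ be entire, with $|g(\zeta)|\le e^{A(1+|\zeta|)}$ and $A\ge1$. For any integer $n\ge36A^2$,*
$$\max_{[-1,1]}|g|\le2\max_{i\in\mathbb Z,\ |i|\le n}|g(i/n)|+3 .$$

*Proof.* Let $P$ be the Taylor polynomial of $g$ of degree $\lceil5A\rceil\le6A$. Cauchy's estimates on $|\zeta|=2$ give $|g-P|\le e^{3A}2^{-5A}\le1$ on $[-1,1]$. Markov's inequality gives $\max|P'|\le36A^2\max|P|$ there. Every point is within $1/(2n)$ of the grid, so $\max|P|\le2\max_i|P(i/n)|$. ∎

**Lemma 3.3** (Thin sets). *For each large integer $j$, let $F_j\subset H^s$ be closed, let $\mathcal E_j$ be a set of $n_j$ vectors of norm at most one, and let $\epsilon_j>0$. Assume that $\sum j^2n_j^2\epsilon_j<\infty$, and that for each $u\in F_j$ there is $e\in\mathcal E_j$ such that*
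$$\theta\in[-1,1],\quad u+\theta e\in F_j\quad\Longrightarrow\quad|\theta|\le\epsilon_j. \tag{3.3}$$
*Then $\limsup F_j$ is shy and $\liminf F_j$ is meager.*

*Proof.* Let $w=\sum_j\sum_{e\in\mathcal E_j}\theta_{j,e}\,e$, where the $\theta_{j,e}$ are independent and uniform on $[-\delta_j,\delta_j]$, with $\delta_j=1/(2j^2n_j)$. The law of $w$ has compact support. Let $F_{j,e}$ be the set of $u\in F_j$ for which (3.3) holds. It is Borel, because its complement in $F_j$ is an $F_\sigma$.

Fix $u_0$ and all coefficients except $\theta_{j,e}$. The values of $\theta_{j,e}$ for which $u_0+w\in F_{j,e}$ form a set of diameter at most $\epsilon_j$. Therefore
$$\mathbb P(u_0+w\in F_j)\le\frac{n_j\epsilon_j}{2\delta_j}=j^2n_j^2\epsilon_j .$$
The Borel–Cantelli lemma gives the first claim. The sets $\bigcap_{j\ge J}F_j$ are closed and shy, hence have empty interior. This gives the second. ∎

### 3.4. Relation to earlier work

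**Analogies.** Bourgain [2] asked whether Hamiltonian equations on tori have unbounded Sobolev orbits. Arbitrarily large finite growth was obtained in [8] and, for a quasilinear model, in [22]. Unbounded orbits are known on $\mathbb R\times\mathbb T^d$ [13], and they are Baire generic for the integrable Szegő equation [11]. Chen has recently obtained them for the defocusing cubic Schrödinger equation on the square torus [4] and for the periodic half-wave equation [5]. Alazard and Said [1] proved Baire generic loss of regularity for the two-dimensional Euler equation. The passage from instability to Baire genericity is due to Hani [12], and Lemma 3.3 is a quantitative variant of it.

Reducing short waves to an ordinary differential system is classical in fluid stability [10, 20]. Koch [16] used linearized growth to obtain nonlinear instability for the Euler equation. Martin and Yuen [21] observed numerically that the unbounded instability region of a plane wave makes energy leak to high modes in the cubic case of (1.3). Linear cascades for forced operators of order zero are studied in [7]. Section 4 draws on trace formulas [27], on Kotani theory [17, 9], and on the use of imaginary spectral parameters in [15].

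**Differences.** The cascade results above concern particular solutions or sets that are large in the sense of Baire, and a residual set can be shy. We know of no earlier result, for a non-integrable Hamiltonian equation on a torus, in which almost every solution is unbounded.

Our proof does not start from a reference solution whose dynamics is understood. Propositions 5.2 and 5.3 show that *every* nontrivial solution amplifies some short wave, as long as its own norm is under control. Compared with [3], the equations are unforced and fully nonlinear, time is unbounded, and the dimension is essential.

## 4. Linear analysis

Subsection 4.1 gives an exact formula. We use it first when all real $z$ are available, and then when only $|z|\le1$ is.

### 4.1. A Poisson formula

Let $c>0$, $V$ real and $q$ complex be continuous on $[0,T]$. Put $\tau=\int_0^Tc\,dt$, and consider, for $z\in\mathbb C$,
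$$\dot a=i(zc+V)a+iqb,\qquad\dot b=-i(zc+V)b-i\bar qa,\qquad(a,b)(0)=(1,0). \tag{4.1}$$

**Lemma 4.1.** *The function $a(T,\cdot)$ is entire, and*
$$|a(T,z)|\le\exp\Big(\tau|\operatorname{Im}z|+\int_0^T|q|\,dt\Big). \tag{4.2}$$
*Moreover $|a(T,z)|\ge1$ for real $z$, and for $y>0$,*
$$\log|a(T,-iy)|=\tau y+\frac y\pi\int_{\mathbb R}\frac{\log|a(T,z)|}{z^2+y^2}\,dz. \tag{4.3}$$

*Proof.* Gronwall's lemma applied to $|a|^2+|b|^2$ gives (4.2). If $\operatorname{Im}z=-y\le0$, then
$$\frac d{dt}\big(|a|^2-|b|^2\big)=2yc\,\big(|a|^2+|b|^2\big). \tag{4.4}$$
Hence $|a(T,z)|\ge e^{\tau y}$. So $\log|a(T,z)|+\tau\operatorname{Im}z$ is harmonic and bounded in the lower half-plane, and continuous up to the boundary. It equals its Poisson integral. ∎

### 4.2. A full line of resonances

Write $q^h(t)=h^{-1}\int_t^{t+h}q$.

**Proposition 4.2** (Amplification by an arbitrary pump). *Let $c=1$ and $0<h<T$, with $h\,(2\|V\|_\infty+\|q\|_\infty)\le1$. Then*
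$$\max_{z\in\mathbb R,\ |z|\le T/h^2}\log|a(T,z)|\ge\frac h{13}\int_0^{T-h}|q^h|^2dt-1 .$$

*Proof.* Take $z=-iy$ with $y=1/h$, and let $r=b/a$. By (4.4), we have $|r|<1$ and
$$\frac d{dt}\log(|a|^2-|b|^2)=2y\,\frac{1+|r|^2}{1-|r|^2}\ge2y+4y|r|^2 .$$
Thus $\log|a(T,-iy)|-yT\ge2y\|r\|_{L^2(0,T)}^2$. The function $r$ solves the Riccati equation
$$-i\bar q=\dot r+2yr+2iVr+iqr^2 .$$
Averaging over $[t,t+h]$ gives
$$|q^h(t)|\le y|r(t)|+y|r(t+h)|+\frac{3y}h\int_t^{t+h}|r| .$$
Hence $\|q^h\|_{L^2(0,T-h)}\le5y\|r\|_{L^2(0,T)}$, and
$$\log|a(T,-iy)|-yT\ge\frac{2h}{25}\|q^h\|^2_{L^2(0,T-h)} .$$
In (4.3), the region $|z|>T/h^2$ contributes at most $2yh^2\|q\|_\infty/\pi\le1$, by (4.2). The remaining region contributes at most the maximum in the statement. ∎

### 4.3. A bounded band of resonances

With only $|z|\le1$ available, a pump that oscillates too fast may escape. We need a criterion that excludes this at any amplitude.

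Let $\phi\in C^1([0,T])$ satisfy $|\phi|+|\dot\phi|\le R$. Put $\rho=\sigma'(\phi)$, and let $\Phi(t,z)$ be the fundamental matrix of
$$\dot\alpha=-z\beta,\qquad\dot\beta=z\rho\,\alpha. \tag{4.5}$$
Assume that $T$ is a multiple of $L$, and cut $[0,T]$ into windows $W$ of length $L$. Write $\langle\cdot\rangle$ for the average over $[0,T]$ and $\langle\cdot\rangle_W$ for the average over $W$. Define step functions by setting, on $W$,
$$M=\langle\rho\rangle_W^{1/2},\qquad X=\langle(\rho-M^2)\phi\rangle_W,\qquad Z=\langle\dot\phi^2\rangle_W .$$

**Proposition 4.3** (Amplification by a slow pump). *There is $C=C(R,\sigma)$ such that, for $0<\eta\le y\le1$,*
$$\frac{C+\max_{-1\le z\le1}\log\|\Phi(T,z)\|}{\eta T}\ \ge\ \frac{y^2}2\Big\langle\frac{\frac32X-Z}M\Big\rangle-C\Big(y^3+\frac1{yL}+\eta L\Big).$$

*Proof.* Let $c=\sqrt\rho$. It is bounded above and below by positive constants.

*Step 1: reduction to (4.1).* The functions
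$$a=\sqrt c\,\alpha+i\beta/\sqrt c,\qquad b=\sqrt c\,\alpha-i\beta/\sqrt c$$
solve the system (4.1) with $V=0$ and $q=-i\dot c/(2c)$. Choose the solution with $(a,b)(0)=(1,0)$. Then $|a(T,z)|\le C\|\Phi(T,z)\|$ for real $z$.

For $z=-iy$, the quotient $m_y=i\beta/\alpha$ satisfies
$$\dot m_y=y(\rho-m_y^2),\qquad m_y(0)=c(0). \tag{4.6}$$
So it stays between $\min c$ and $\max c$. We have $\dot\alpha=ym_y\alpha$ and $a=\alpha(\sqrt c+m_y/\sqrt c)$, whence $\log|a(T,-iy)|=yT\langle m_y\rangle+O(1)$. Formula (4.3) becomes
$$\langle m_y-c\rangle=\frac1{\pi T}\int_{\mathbb R}\frac{\log|a(T,z)|}{z^2+y^2}\,dz+O\Big(\frac1{yT}\Big).$$

*Step 2: removal of $|z|>1$.* The kernel
$$\frac{1-y^2}{z^2+\eta^2}-\frac1{z^2+y^2}$$
is nonpositive for $|z|\ge1$, and at most $(z^2+\eta^2)^{-1}$ everywhere. Since $\log|a|\ge0$, we obtain
$$(1-y^2)\langle m_\eta-c\rangle-\langle m_y-c\rangle\le\frac{C+\max_{-1\le z\le1}\log\|\Phi(T,z)\|}{\eta T}. \tag{4.7}$$

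*Step 3: the slow Riccati solution.* Dividing (4.6) by $m_\eta$ gives $\langle m_\eta\rangle=\langle\rho/m_\eta\rangle+O(1/(\eta T))$. On each window $m_\eta$ varies by $O(\eta L)$, so $\langle\rho/m_\eta\rangle=\langle M^2/m_\eta\rangle+O(\eta L)$. As $m_\eta+M^2/m_\eta\ge2M$, it follows that
$$\langle m_\eta\rangle\ge\langle M\rangle-C\eta L-\frac C{\eta T}.$$
Write $m=m_y$. Up to these errors, the left side of (4.7) is at least
$$\langle M-m\rangle-y^2\langle M-c\rangle. \tag{4.8}$$

*Step 4: estimate on one window.* We have $\langle c^2\rangle_W=M^2$, and (4.6) gives $\langle m^2\rangle_W=M^2+O(1/(yL))$. With $Y=y^{-2}\langle(m-M)^2\rangle_W$, this yields
$$2M\langle M-m\rangle_W=y^2Y+O\Big(\frac1{yL}\Big),\qquad 2M\langle M-c\rangle_W=\langle(c-M)^2\rangle_W. \tag{4.9}$$

Let $\phi_*$ satisfy $\sigma'(\phi_*)=M^2$. Since $0<(\log\sigma')'\le2$,
$$(\rho-M^2)(\phi-\phi_*)\ge(c^2-M^2)(\log c-\log M)\ge2(c-M)^2 .$$
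The last step compares the logarithmic and arithmetic means. Averaging over $W$ gives
$$\langle(c-M)^2\rangle_W\le X/2. \tag{4.10}$$

Finally, $\rho-M^2=y^{-1}\partial_t(m-M)+(m-M)(m+M)$ on $W$. Multiply by $\phi$, integrate by parts, and use the Cauchy–Schwarz inequality:
$$X\le\sqrt Y\,(\sqrt Z+Cy)+\frac C{yL}\le\frac{Y+Z}2+Cy+\frac C{yL}. \tag{4.11}$$
By (4.9)–(4.11),
$$2M\big(\langle M-m\rangle_W-y^2\langle M-c\rangle_W\big)\ge y^2\big(\tfrac32X-Z\big)-Cy^3-\frac C{yL}.$$
Divide by $2M$, average over the windows, and insert the result in (4.8). ∎

## 5. Nonlinear analysis

Subsection 5.1 shows that the systems of Section 4 govern short waves on top of any solution. Subsections 5.2 and 5.3 then prove the two theorems.

### 5.1. Short waves on an arbitrary background

For a solution of (1.1), let $\Phi(t,x,z)$ be the fundamental matrix of (4.5) with $\rho=\sigma'(\phi(t,x))$. We identify $\mathbb C$ with $\mathbb R^2$.

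For a solution of (1.3), the differential of $f(|u|^2)u$ is $w\mapsto Vw+q\bar w$, where
$$V=f(|u|^2)+|u|^2f'(|u|^2),\qquad q=f'(|u|^2)u^2 .$$
Let $(a_k,b_k)$ solve (4.1) with coefficients $1$, $\hat V(t,0)$ and $\hat q(t,k)$.

**Lemma 5.1** (Reduction to an ordinary differential system). *Fix $R,T>0$. In each case below there is $e\in H^s$, with $\|e\|_{H^s}\le1$, such that the stated inequality holds for all solutions $u,\tilde u$ bounded by $R$ in $H^s$ on $[0,T]$ with $\tilde u(0)=u(0)+\theta e$ and $\theta\in[-1,1]$.*

(a) *For (1.1), given $z\in[0,1]$ and $\mathbf v\in\{1,i\}$:*
$$|\theta|\,\big(\|\Phi(T,\cdot,z)\mathbf v\|_{L^2}-1\big)\le2^{s+2}R .$$

(b) *For (1.3), given $z\in\mathbb R$ and $k\in\mathbb Z^d$:*
$$|\theta|\,\big(|a_k(T,z)|-1\big)\le2R .$$

*Here $\Phi$ and $a_k$ are associated with $u$, while $e$ does not depend on $u$, $\tilde u$ or $\theta$.*

*Proof.* Let $\xi=\xi_n$ be the sequence of Assumption 1.1 in case (a), and that of Lemma 3.1 in case (b). Take, respectively,
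$$e=\langle\xi\rangle^{-s}\,\mathbf v\cos(\xi\cdot x),\qquad e=\langle\xi\rangle^{-s}e^{i\xi\cdot x}.$$
Below, $o(1)$ refers to $n\to\infty$ and is uniform in $u$, $\tilde u$, $\theta\ne0$ and $t\in[0,T]$.

Put $w=\theta^{-1}\langle\xi\rangle^s(\tilde u-u)$. The solutions are bounded in $L^\infty$, so Gronwall's lemma gives $\|w\|_{L^2}\le C(R,T)$. Hence $\|\tilde u-u\|_{L^2}=o(1)$. By interpolation with the $H^s$ bound, $\|\tilde u-u\|_{L^\infty}=o(1)$. Thus $w$ solves the equation linearized at $u$, up to an error that is $o(1)$ in $L^2$.

(a) The linearized system is $\partial_tw_1=-p(D)w_2$, $\partial_tw_2=p(D)(\rho w_1)$. The entries of $\Phi$ and $\rho\Phi$ are bounded in the algebra $H^s$. For $g$ in a bounded subset of $H^s$,
$$\|(p(D)-z)(ge^{\pm i\xi\cdot x})\|_{L^2}^2=\sum_l|p(l\pm\xi)-z|^2|\hat g(l)|^2=o(1).$$
So $\Phi\mathbf v\cos(\xi\cdot x)$ also solves the linearized system up to $o(1)$, with the same initial value as $w$. By Gronwall's lemma, it differs from $w$ by $o(1)$ in $L^2$.

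The part of $w(T)$ at frequencies larger than $|\xi|/2$ therefore has $L^2$ norm $2^{-1/2}\|\Phi\mathbf v\|_{L^2}+o(1)$. Hence
$$2R\ge\|(\tilde u-u)(T)\|_{H^s}\ge2^{-s}|\theta|\big(2^{-1/2}\|\Phi\mathbf v\|_{L^2}-o(1)\big).$$
Taking $n$ large proves (a).

(b) The linearized equation is $\partial_tw=iQ(D)w+i(Vw+q\bar w)$. Put $\xi'=k-\xi$ and $\omega=\frac12(Q(\xi)-Q(\xi'))$, so that $Q(\xi)-\omega=Q(\xi')+\omega=z+o(1)$. Set
$$w^{\rm app}=a_k\,e^{i(\omega t+\xi\cdot x)}+\bar b_k\,e^{i(-\omega t+\xi'\cdot x)}.$$
By (4.1), it solves the linearized equation up to $o(1)$ and up to the terms
$$\sum_{l\ne0}g_l(t)\,e^{i(\omega t+(\xi+l)\cdot x)}+\sum_{l\ne0}g'_l(t)\,e^{i(-\omega t+(\xi'+l)\cdot x)}.$$
Up to a factor $i$, the coefficients are
$$g_l=\hat V(l)a_k+\hat q(k+l)b_k,\qquad g'_l=\hat V(l)\bar b_k+\hat q(k+l)\bar a_k .$$

The solutions $u$ under consideration are bounded in $H^s$, with $\partial_tu$ bounded in $H^{s-2}$. They form a relatively compact subset of $C([0,T]\times\mathbb T^d)$. So $(g_l)$ and $(g_l')$ range over a relatively compact subset of $C([0,T];\ell^2)$.

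In Duhamel's formula, the terms of index $l$ carry the time frequencies $Q(\xi+l)-\omega$ and $Q(\xi'+l)+\omega$. By Lemma 3.1, their moduli tend to infinity for each $l\neq0$. The Riemann–Lebesgue lemma is uniform on compact sets, so the total contribution is $o(1)$ in $L^2$.

Gronwall's lemma now gives $\|w-w^{\rm app}\|_{L^2}=o(1)$. Therefore
$$2R\ge|\theta|\,|\hat w(T,\xi)|\ge|\theta|\big(|a_k(T,z)|-o(1)\big).\qquad∎$$

### 5.2. Bounded dispersion relations

The bound $p\le1$ forces the solution to be a slow pump on average. A virial identity makes this precise.

**Proposition 5.2** (Every nonconstant bounded solution amplifies short waves). *Let $s_0>d/2$ and $R\ge1$. There are $\kappa_0>0$ and an integer $L$ with the following property. If $T$ is a large enough multiple of $L$, then every solution of (1.1) with $\mathcal N_{s_0}(T)\le R$ and $\mathcal H\ge1/R$ satisfies*
$$\int_{\mathbb T^d}\max_{-1\le z\le1}\log\|\Phi(T,x,z)\|\,dx\ge\kappa_0T .$$

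*Proof.* Both $\phi$ and $\partial_t\phi$ are bounded in $L^\infty$, so Proposition 4.3 applies at every $x$ with the same constant. Fix a window $W$. Here $o(1)$ refers to $L\to\infty$, uniformly in $W$ and in the solution. Set
$$S(x)=\langle\sigma(\phi)\rangle_W,\qquad\bar S=\int S\,dx,\qquad\Theta=\int\langle(\psi-\psi_0)^2\rangle_W\,dx .$$

For $\xi\ne0$, system (1.2) gives $\widehat{\sigma(\phi)}(\xi)=\partial_t\hat\psi(\xi)/p(\xi)$ and $\partial_t\hat\phi(\xi)=-p(\xi)\hat\psi(\xi)$. Integrating by parts in time,
$$\big\langle\widehat{\sigma(\phi)}(\xi)\big\rangle_W=O\Big(\frac1{p(\xi)L}\Big),\qquad
\big\langle\widehat{\sigma(\phi)}(\xi)\,\overline{\hat\phi(\xi)}\big\rangle_W=\big\langle|\hat\psi(\xi)|^2\big\rangle_W+O\Big(\frac1{p(\xi)L}\Big).$$
The Fourier tails are uniformly small by the $H^{s_0}$ bound. Summing over $\xi\neq0$, we get
$$\|S-\bar S\|_{L^2}=o(1),\qquad\int\langle\sigma(\phi)(\phi-\phi_0)\rangle_W\,dx=\Theta+o(1). \tag{5.1}$$
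Convexity gives $G(\phi)-G(\phi_0)\le\sigma(\phi)(\phi-\phi_0)$. Hence
$$1/R\le\mathcal H\le\tfrac32\Theta+o(1). \tag{5.2}$$

Let $X'=\langle(\sigma(\phi)-S)\phi\rangle_W$, the covariance in time of $\sigma(\phi)$ and $\phi$. Since $\int(\phi-\phi_0)\,dx=0$, formula (5.1) yields $\int X'dx=\Theta+o(1)$. Since $p\le1$ and $p(0)=0$, we also have $\int Z\,dx\le\Theta$.

The functions $\sigma$ and $\sigma'-\sigma$ are nondecreasing, so $X\ge X'\ge0$. By (3.1), $S\le M^2\le2S$. Therefore
$$\frac{\frac32X-Z}M\ge\frac1{\sqrt S}\Big(\frac3{2\sqrt2}X'-Z\Big).$$
The function $S$ is bounded above and below by positive constants, while $X'$ and $Z$ are bounded. By (5.1), we may replace $S$ by $\bar S$ after integration in $x$. This gives
$$\int\frac{\frac32X-Z}M\,dx\ge\Big(\frac3{2\sqrt2}-1\Big)\frac\Theta{\sqrt{\bar S}}-o(1).$$
Now $3>2\sqrt2$. By (5.2), the right side is at least some $\kappa_1>0$ for all large $L$.

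Integrate Proposition 4.3 in $x$. Choose $y$ small, then $L$ large, then $\eta$ small, so that its right side is at least $\kappa_1y^2/8$. The claim follows with $\kappa_0=\kappa_1y^2\eta/16$. ∎

*Proof of Theorem 1.5.* Fix an integer $R$ and a rational $s_0\in(d/2,s)$. Take $\kappa_0,L$ from Proposition 5.2, put $T=jL$, and define the closed sets
$$F_j=\big\{u_0\in H^s:\ \mathcal H\ge1/R,\ \ \mathcal N_{s_0}(T)\le R,\ \ \mathcal N_s(T)\le e^{\kappa_0T/4}\big\}.$$
Let $j$ be large and $u_0\in F_j$. By Jensen's inequality,
$$\int\max_{-1\le z\le1}\|\Phi(T,x,z)\|\,dx\ge e^{\kappa_0T}.$$

Each entry of $\Phi(T,x,\cdot)$ is entire, is even or odd, and is bounded by $e^{CT|z|}$. Apply Lemma 3.2 at each $x$, with a common grid of $O(j^2)$ points. We find a grid point $z\in[0,1]$ and $\mathbf v\in\{1,i\}$ with
$$\|\Phi(T,\cdot,z)\mathbf v\|_{L^2}\ge\frac{e^{\kappa_0T}}{Cj^2}\ge e^{\kappa_0T/2}+1 .$$

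Let $\mathcal E_j$ consist of the vectors given by Lemma 5.1(a), with the bound $e^{\kappa_0T/4}$, for all such pairs $(z,\mathbf v)$. Then (3.3) holds with $n_j=O(j^2)$ and $\epsilon_j=2^{s+2}e^{-\kappa_0jL/4}$. By Lemma 3.3, $\limsup F_j$ is shy and $\liminf F_j$ is meager.

Discard these sets for all $R$ and $s_0$, together with the constants, which form a closed, shy and meager subspace. Let $u_0$ be a remaining datum for which (1) fails. Its solution is global and satisfies the first two conditions defining $F_j$, for some $R,s_0$ and all $j$. So the third condition fails for all large $j$ (for infinitely many $j$ in the Baire version). As $\mathcal N_s$ is nondecreasing, (2) follows. ∎

*Proof of Corollary 1.6.* Let $\lambda=2\sigma''(0)/(3\sigma'(0))$. The change $u\mapsto\lambda u$ replaces $\sigma$ by $\lambda\sigma(\cdot/\lambda)$, so we may assume that $\sigma''/\sigma'=3/2$ at the origin. This ratio lies in $(1,2)$ on some interval $[-\delta,\delta]$. Extend it from there to a smooth function on $\mathbb R$ with values in $[1,2]$, and integrate. The new nonlinearity satisfies Assumption 1.2, and it has the same solutions as long as $|\phi|\le\delta$. Apply Theorem 1.5. ∎

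### 5.3. Non-elliptic Schrödinger equations

Here conservation of mass prevents the pump $q$ from vanishing. A bound on the $H^s$ norm prevents it from spreading over too many frequencies.

**Proposition 5.3** (Every nonzero solution amplifies short waves). *Let $R\ge1$. There are $C,\kappa_0>0$ with the following property. Let $K\ge1$ and $T\ge2$, and let $u$ solve (1.3) with $1/R\le\|u_0\|_{L^2}\le R$ and $\mathcal N_s(T)\le K^s$. Then $\|q\|_{L^\infty}\le CK^\nu$, and there are $k\in\mathbb Z^d$ and $z\in\mathbb R$ such that*
$$|k|\le CK^\nu,\qquad|z|\le CTK^{2\nu},\qquad\log|a_k(T,z)|\ge\kappa_0TK^{-\nu}-1 .$$

*Proof.* Interpolation with the conserved $L^2$ norm gives $\|u\|_{L^\infty}^2\le CK^d$ and $\|\nabla u\|_{L^2}\le CK$. Put $\Lambda=K^{d\mu}$. By Assumption 1.4,
$$|f(|u|^2)|+|V|+|q|\le C\Lambda K^d .$$
Moreover, on the disc $|u|^2\le CK^d$, the differential of $u\mapsto f'(|u|^2)u^2$ is bounded by $C\Lambda|u|$.

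The set where $|u|^2\ge1/(2R^2)$ carries mass at least $1/(2R^2)$, and $|f'(|u|^2)|\ge1/(C\Lambda)$ on it. Hence
$$\|q(t)\|_{L^1}\ge\frac1{C\Lambda},\qquad\|\nabla q(t)\|_{L^1}\le C\Lambda K. \tag{5.3}$$

For a small $\delta\in(0,1)$, set
$$h=\delta^2\Lambda^{-4}K^{-d},\qquad N=\delta^{-1}\Lambda^2K .$$
We have $|e^{it'Q(\xi)}-1|\le C|t'|^{1/2}|\xi|$. Since $d\ge2$, Duhamel's formula gives, for $0\le t'\le h$,
$$\|u(t+t')-u(t)\|_{L^2}\le Ch^{1/2}K+Ch\Lambda K^d\le C\delta\Lambda^{-2}.$$
Therefore $\|q^h(t)-q(t)\|_{L^1}\le C\delta/\Lambda$.

Let $\chi$ be smooth, supported in the unit ball, with $0\le\chi\le1$ and $\chi(0)=1$. The operator $\chi(D/N)$ is bounded on $L^1$ uniformly in $N$, and
$$\|q-\chi(D/N)q\|_{L^1}\le CN^{-1}\|\nabla q\|_{L^1}\le C\delta/\Lambda .$$
Fix $\delta$ small, independently of $K$ and $T$. By (5.3), $\|\chi(D/N)q^h(t)\|_{L^1}\ge1/(C\Lambda)$ for $t\le T-h$. Parseval's identity then gives
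$$\sum_{|k|\le N}|\widehat{q^h}(t,k)|^2\ge\frac1{C\Lambda^2}.$$
So there is $k$ with $|k|\le N$ and
$$\int_0^{T-h}|\widehat{q^h}(t,k)|^2dt\ge\frac T{C\Lambda^2N^d}.$$

For small $\delta$, the condition on $h$ in Proposition 4.2 holds. We obtain $z$ with $|z|\le T/h^2$ and
$$\log|a_k(T,z)|\ge\frac{hT}{C\Lambda^2N^d}-1\ge\frac{\kappa_0T}{\Lambda^{2d+6}K^{2d}}-1 .$$
Finally, $\Lambda^{2d+6}K^{2d}=K^\nu$, and $N$, $1/h$ and $\Lambda K^d$ are all at most $CK^\nu$. ∎

*Proof of Theorem 1.7.* Fix an integer $R$, and take $\kappa_0$ from Proposition 5.3. For large $j$, define $K_j\geq1$ by
$$K_j^\nu=\frac{\kappa_0}{s+2d+20}\cdot\frac j{\log j},$$
and set
$$F_j=\big\{u_0\in H^s:\ 1/R\le\|u_0\|_{L^2}\le R,\ \ \mathcal N_s(j)\le K_j^s\big\}.$$
Let $u_0\in F_j$ with $j$ large. Proposition 5.3 gives $|q|\le j$, and it provides $|k|\le j$ and $|z|\le j^3$ with
$$|a_k(j,z)|\ge e^{-1}j^{s+2d+20}.$$

By (4.2), Lemma 3.2 applies to $\zeta\mapsto a_k(j,j^3\zeta)$ with $A=j^4$. We may therefore take $z$ in a fixed grid of $O(j^8)$ points, at the cost of a constant factor in this lower bound.

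Let $\mathcal E_j$ consist of the vectors given by Lemma 5.1(b), with the bound $K_j^s\le j^s$, for all these pairs $(k,z)$. Then (3.3) holds with
$$n_j=O(j^{d+8}),\qquad\epsilon_j=O(j^{-2d-20}).$$
Thus $j^2n_j^2\epsilon_j=O(j^{-2})$, and Lemma 3.3 applies.

Discard the resulting sets for all $R$, together with $u_0=0$. Each remaining datum satisfies $\mathcal N_s(j)>K_j^s$ for some $R$ and all large $j$ (infinitely many $j$ in the Baire version). Monotonicity of $\mathcal N_s$ concludes the proof. ∎

**Remark 5.4** (Global solutions). Let $d=2$ and $s\ge2$, and take the relativistic nonlinearity $f(\varrho)=1-(1+\varrho)^{-1/2}$. The map $u\mapsto f(|u|^2)u$ has bounded first and second derivatives. So the $H^1$ norm grows at most exponentially, and
$$\|f(|u|^2)u\|_{H^2}\le C\big(\|u\|_{H^2}+\|\nabla u\|_{L^4}^2\big)\le C(1+\|u\|_{H^1})\|u\|_{H^2}.$$
Every solution is therefore global, and almost every one grows at least polynomially. For the cubic equation on $\mathbb T^2$, small mass global existence is proved in [19] for certain forms with commensurable coefficients. Those forms do not satisfy Assumption 1.3.

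**Remark 5.5** (What is not proved). The lower bounds concern the space in which the data are typical, and we make no claim about $C^\infty$ data. We do not know whether the exponent $s/\nu$ is sharp. For bounded $p$ and polynomial $\sigma$, we only obtain the alternative of Corollary 1.6. The argument needs an interval of resonances at infinity, so it does not apply to the one-dimensional equation of [3] or to definite or rational forms $Q$.
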